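# Generic singularity of convolutions of Cantor measures via aligned drifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convolution of two self-similar measures on the line that are carried by Cantor sets and whose dimensions add up to more than one. For Lebesgue almost every choice of the parameters, this convolution is absolutely continuous.

We prove that the topological counterpart of this statement is false. In a non-empty open subset of the space of all ratios, translations and weights, the convolution is singular for a residual set of parameters. Two maps in each system suffice. With three maps, the sum of the dimensions can be arbitrarily close to two.

The proof uses *aligned pairs*: systems with rational parameters whose 2-adic and 3-adic valuations drift in a common direction. Aligned pairs are dense, and they also give explicit singular convolutions of full dimension. One example is the convolution square of the measure defined by $x/2$ and $(x+2)/3$ with weights $1/4$ and $3/4$.

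## 1. Introduction

### 1.1. Framework

Sums of Cantor sets appear in the unfolding of homoclinic tangencies. Palis [Pa] conjectured that, generically, such a sum either has measure zero or contains an interval. For nonlinear regular Cantor sets whose dimensions add up to more than one, Moreira and Yoccoz [MY] obtained intervals on an open and dense set of pairs.

The corresponding problem for measures is the absolute continuity of a convolution. Here the positive results concern Lebesgue typical parameters. They begin with Marstrand's projection theorem [Ma, HT] and include [Sh, SS, DGS]; see [SSS] for the related case of a single non-homogeneous self-similar measure. This paper deals with parameters that are typical in the sense of Baire.

A *system* with $k\ge 2$ maps is a triple $\Phi=(r,t,p)$, where $r\in(0,1)^k$, $t\in\mathbb R^k$, and $p$ is a probability vector with positive entries. These triples form a manifold $\mathcal P_k$. Writing $f_i(x)=r_ix+t_i$, we denote by $\mu_\Phi$ the unique compactly supported probability measure with $\mu_\Phi=\sum_i p_i\,(f_i)_*\mu_\Phi$, see [Hu].

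The *similarity dimension* $s(\Phi)$ and, for $q>1$, the *$L^q$ similarity dimension* $d_q(\Phi)>0$ are defined by

$$
s(\Phi)=\frac{\sum_i p_i\log p_i}{\sum_i p_i\log r_i},
\qquad
\sum_i p_i^{\,q}\,r_i^{-(q-1)d_q(\Phi)}=1. \tag{1.1}
$$

Both depend continuously on $\Phi$. Jensen's inequality gives $d_q(\Phi)\le s(\Phi)$, with equality only for the *natural weights* $p_i=r_i^{\,s(\Phi)}$.

A system is *separated* if the images under the maps $f_i$ of the convex hull of $\operatorname{supp}\mu_\Phi$ are pairwise disjoint. In that case $\mu_\Phi$ is carried by a Cantor set and has dimension $s(\Phi)$.

**Definition 1.1** (Supercritical pair)**.** A pair $(\Phi,\Psi)\in\mathcal P_k\times\mathcal P_{k'}$ is *supercritical* if both systems are separated and $s(\Phi)+s(\Psi)>1$.

Supercritical pairs form an open set. Given such a pair, multiply the translations of $\Psi$ by a factor $u$. By Marstrand's theorem for measures [HT], the resulting convolution is absolutely continuous for almost every $u$. Hence $\mu_\Phi*\mu_\Psi$ is absolutely continuous for almost every supercritical pair. The analogue for measures of Palis' conjecture is the following.

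**Question 1.** Is $\mu_\Phi*\mu_\Psi$ absolutely continuous for a residual set of supercritical pairs?

The singular examples recalled in Section 1.2 lie in nowhere dense families and leave this question open. We answer it negatively.

**Theorem A.** *Let $k,k'\ge2$. In each of the following open sets, the parameters for which the indicated measure is singular with respect to Lebesgue measure form a dense $G_\delta$ subset:*

1. *$\{(\Phi,\Psi)\in\mathcal P_k\times\mathcal P_{k'} : d_{3/2}(\Phi)+d_{3/2}(\Psi)<1\}$, for the measure $\mu_\Phi*\mu_\Psi$;*
2. *$\{\Phi\in\mathcal P_k : d_{3/2}(\Phi)<1/2\}$, for the measure $\mu_\Phi*\mu_\Phi$;*
3. *$\{\Phi\in\mathcal P_k : d_2(\Phi)+d_2(\Psi)<1\}$, for the measure $\mu_\Phi*\mu_\Psi$, where $\Psi$ is any fixed system with rational translations and all ratios equal to $1/6$.*

*Moreover, the set in (1) contains a non-empty open set of supercritical pairs.*

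**Remark 1.2.** In that open set of supercritical pairs, absolute continuity has full Lebesgue measure and is meagre. Also, the set in (1) is a neighbourhood of every pair with $s(\Phi)+s(\Psi)=1$, unless both systems have natural weights.

**Question 2.** Is the exponent $3/2$ in Theorem A optimal? What is the generic behaviour when both systems are required to have natural weights?

Our argument answers neither question. It perturbs the weights together with the ratios, and it needs a gap between $d_q$ and $s$.

### 1.2. Singularity without loss of dimension

There are two familiar ways of proving that a supercritical measure is singular.

The first goes back to Erdős [Er]. A Pisot contraction ratio prevents the Fourier transform from tending to zero. Nazarov, Peres and Shmerkin [NPS] used this for the central Cantor measures with ratios $1/3$ and $1/4$. They showed that the convolution is singular when one factor is rescaled by a number from a dense $G_\delta$ set. In this construction the ratios cannot be moved, and no particular scaling factor is identified.

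The second is a loss of dimension caused by exact overlaps, as in Garsia's work [Ga]. Simon and Vágó [SV] combined it with a Baire argument to get residual singularity in certain one-parameter families of homogeneous self-similar measures. See [Ne] for exceptional parameters in the non-homogeneous case, and [BB] for a Baire argument giving slow Fourier decay in special families.

Neither mechanism is present at a generic supercritical pair. If some $\log r_i/\log r_j$ is irrational, the Fourier transform of $\mu_\Phi$ tends to zero, by Li and Sahlsten [LS]. If some $\log r_i/\log r'_j$ is irrational, where $r'_j$ is a ratio of $\Psi$, then $\mu_\Phi*\mu_\Psi$ has dimension one, by Hochman and Shmerkin [HS]. We introduce a dense class of pairs in which singularity has a different cause.

For $v=(a,b)\in\mathbb Z^2$ put

$$
\lambda(v)=2^{-a}3^{-b}.
$$

The entries of $v$ may have opposite signs.

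**Definition 1.3** (Aligned pair)**.** A system $\Phi=(r,t,p)$ is *arithmetic* if its translations are rational and $r_i=\lambda(v_i)$ for some $v_i\in\mathbb Z^2$. Its *drift* is

$$
m(\Phi)=\sum_i p_iv_i\in\mathbb R^2 .
$$

A pair of arithmetic systems is *aligned* if the two drifts have positive entries and are proportional.

**Theorem B.** *Let $(\Phi,\Psi)$ be an aligned pair. Then $\mu_\Phi*\mu_\Psi$ is singular in each of the following cases:*

- *(a) $d_{3/2}(\Phi)+d_{3/2}(\Psi)<1$;*
- *(b) all ratios of $\Psi$ are equal and $d_2(\Phi)+d_2(\Psi)<1$.*

Several ingredients of the proof have precedents.

- The role of the $p$-adic drifts of a random walk by rational affine maps was identified by Brofferio [Br], in her description of its Poisson boundary.
- Confining partial sums to a lattice is the idea behind [Ga].
- Section 3.2 adapts the recurrence argument of Chung and Ornstein [CO] to two time parameters.
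- Section 3.3 is a law of pure types in the tradition of [JW].
- Comparing the rarity of an event with the size of the region in which it may occur is familiar from directed polymers with heavy-tailed disorder, see [Vi].

## 2. Setting, toy model, and outline of the proof

In Section 2.1 we fix the notation used in the proof of Theorem B. Section 2.2 explains the exponent $3/2$ on an example, and Section 2.3 gives the plan.

### 2.1. Random sums and their walks

Until the end of Section 5, $(\Phi,\Psi)$ is a fixed aligned pair. Objects attached to $\Psi$ carry a prime. We write $m=m(\Phi)$, $m'=m(\Psi)$ and $\eta=\mu_\Phi*\mu_\Psi$. Fix $R>0$ such that every map of the two systems sends $I=[-R,R]$ into itself.

For a word $w=i_1\dots i_n$ let $f_w=f_{i_1}\circ\dots\circ f_{i_n}$, and let $r_w$ and $p_w$ be the corresponding products of ratios and weights.

Let $\omega=(\omega_j)_{j\ge1}$ and $\omega'=(\omega'_j)_{j\ge1}$ be independent sequences of independent letters, with laws $p$ and $p'$. Denote the shift by $\sigma$, and set

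$$
S_n=\sum_{j=1}^n v_{\omega_j},\qquad
Z_n=\sum_{j=1}^n\lambda(S_{j-1})\,t_{\omega_j},\qquad
X(\omega)=\lim_{n\to\infty}Z_n\in I .
$$

Then $X(\omega)$ has law $\mu_\Phi$, and

$$
X(\omega)=Z_n+\lambda(S_n)\,X(\sigma^n\omega). \tag{2.1}
$$

The random variable $Y=X(\omega)+X'(\omega')$ has law $\eta$.

### 2.2. A toy aligned pair

This subsection is heuristic and is not used in the proofs.

Let both systems consist of $x/2$ and $(x+2)/3$, with the same weights. Then $Z_n$ is an integer multiple of $\lambda(S_n)$. If the two walks visit a common site $v$, then $Y/\lambda(v)$ equals, modulo one, a fresh copy of $Y$.

The walks have the same drift and fluctuate on the scale $\sqrt N$ up to time $N$. So they share about $N^{1/2}$ sites, all inside a deterministic region with about $N^{3/2}$ sites.

Let $J$ be a set with $\eta(J)=\rho$. Taking $N\approx\rho^{-2}$, we expect one of the fresh copies of $Y$ to fall in $J$. For a Lebesgue random point $y$, the chance that $y/\lambda(v)\in J+\mathbb Z$ at some site of the region is at most about $\rho^{-3}|J|$. Singularity should therefore follow from the existence of sets with

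$$
|J|\ll\eta(J)^3 .
$$

The exponent $3/2$ in Theorem B is the conjugate exponent of $3$.

### 2.3. Organization and ingredients of the proof

In Section 3 we count the common sites of the two walks and show that $\eta$ is of pure type. In general the steps $v_i$ have negative entries, so we must restrict to times at which the denominators are under control. In Section 4 we construct the sets $J$. Theorem B is proved in Section 5 by a second moment estimate.

In Section 6 we show that aligned pairs are dense and deduce the residual statements in Theorem A. Section 7 contains the examples, including those that prove the last assertion of Theorem A.

**Convention.** In Sections 3–5, the letters $c,C,K$ denote positive constants that depend only on $(\Phi,\Psi)$. We write $|F|$ for the Lebesgue measure of a set $F$. Inequalities between vectors are meant coordinatewise.

## 3. Meetings of the two walks

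We first select the times at which $Z_n$ lies in a lattice of the right size. We then show that the two walks meet often at such times.

### 3.1. Regular times

Both drifts have positive entries. By the strong law of large numbers, we can fix an integer $B\ge0$ such that

$$
\mathbb P\big(S_j\ge -(B,B)\ \text{ for all } j\ge0\big)\ge\tfrac34 , \tag{3.1}
$$

and the same holds for $S'$.

**Definition 3.1** (Regular time)**.** A time $n\ge0$ is *regular* for $\omega$ if $S_n-S_j\ge-(B,B)$ for all $0\le j\le n$. Regular times for $\omega'$ are defined in the same way.

Let $Q=6^BD$, where $D$ is a common denominator of all the translations of $\Phi$ and $\Psi$.

**Lemma 3.2.** *The following hold for $\omega$, and likewise for $\omega'$.*

1. *Each $n\ge0$ is regular with probability at least $3/4$.*
2. *If $n$ is regular for $\omega$ and $0\le j\le n$, then $n-j$ is regular for $\sigma^j\omega$.*
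3. *If $n$ is regular, then $Z_n\in\lambda(S_n)\,Q^{-1}\mathbb Z$.*

*Proof.* The sequences $(S_n-S_{n-i})_{0\le i\le n}$ and $(S_i)_{0\le i\le n}$ have the same law, so (1) follows from (3.1).

For (2), the inequalities required of $\sigma^j\omega$ are among those assumed for $\omega$.

For (3), write

$$
\frac{Z_n}{\lambda(S_n)}=\sum_{j=1}^n\lambda(S_{j-1}-S_n)\,t_{\omega_j}.
$$

By regularity, each $\lambda(S_{j-1}-S_n)$ has the form $2^a3^b$ with $a,b\ge-B$. It thus belongs to $6^{-B}\mathbb Z$. ∎

### 3.2. Counting meetings

**Definition 3.3** (Meeting)**.** Let $\delta\in\mathbb Z^2$. A pair $(n,n')$ of non-negative integers is a *$\delta$-meeting* if $S_n-S'_{n'}=\delta$. It is *regular* if $n$ and $n'$ are regular for $\omega$ and $\omega'$, respectively. A *meeting* is a $0$-meeting.

**Remark 3.4.** The sequences $\lambda(S_n)$ and $\lambda(S'_{n'})$ are strictly decreasing. Hence two distinct $\delta$-meetings $(n,n')$ and $(\tilde n,\tilde n')$ satisfy either $n<\tilde n$ and $n'<\tilde n'$, or the two reverse inequalities.

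So the $\delta$-meetings are totally ordered, and each is determined by either of its coordinates. In particular, the event that $(j,j')$ is the first $\delta$-meeting depends only on the first $j$ letters of $\omega$ and the first $j'$ letters of $\omega'$. The same is true for the first meeting after $(0,0)$.

Let $G_N(\delta)$ be the expected number of regular $\delta$-meetings $(n,n')$ with $n\le N$.

**Proposition 3.5.** *There is $c_0>0$ such that, for every $N\ge1$ and every $\delta\in\mathbb Z^2$,*

$$
G_N(\delta)\le G_N(0)\qquad\text{and}\qquad G_N(0)\ge c_0\sqrt N .
$$

*Proof.* Condition on the event that $(j,j')$ is the first $\delta$-meeting, regular or not. By Remark 3.4, the pair $(\sigma^j\omega,\sigma^{j'}\omega')$ then has the same law as $(\omega,\omega')$.

By Lemma 3.2(2), each regular $\delta$-meeting $(n,n')$ with $n\le N$ gives a regular meeting $(n-j,n'-j')$ of the shifted pair, with $n-j\le N$. The conditional expected number is thus at most $G_N(0)$. Summing over $(j,j')$ proves the first inequality.

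For the second inequality, write $m=\beta m'$ with $\beta>0$. Consider the pairs of integers $(n,n')$ with

$$
1\le n\le N,\qquad \beta n\le n'\le\beta n+\sqrt N .
$$

There are at least $N^{3/2}/2$ of them. For each one,

$$
\mathbb E\,\|S_n-S'_{n'}\|^2\le\|nm-n'm'\|^2+C(n+n')\le CN .
$$

By Chebyshev's inequality, there is $K\ge1$ such that $\|S_n-S'_{n'}\|\le K\sqrt N$ with probability at least $3/4$. By Lemma 3.2(1), with probability at least $1/4$ this bound holds and both times are regular. Summing over the pairs gives

$$
\sum_{\|\delta\|\le K\sqrt N}G_N(\delta)\ \ge\ \frac{N^{3/2}}8 .
$$

The sum has at most $9K^2N$ terms, each at most $G_N(0)$. So we may take $c_0=1/(72K^2)$. ∎

### 3.3. Pure type

The meetings allow us to regard $\eta$ as the stationary measure of a countable family of contractions.

**Proposition 3.6.** *The measure $\eta$ is either singular or absolutely continuous.*

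*Proof.* Let $\theta$ be the probability that there is a meeting other than $(0,0)$. By Remark 3.4, the two sequences start afresh at each meeting. Hence the expected number of meetings is $\sum_{j\ge0}\theta^j$. This number is infinite by Proposition 3.5, so $\theta=1$.

Let $\mathcal A$ be the set of pairs of words $(w,w')$ that can be read up to the first meeting after $(0,0)$. Since $\theta=1$, we have $\sum_{\mathcal A}p_wp'_{w'}=1$. For $(w,w')\in\mathcal A$ we have $r_w=r'_{w'}$. Thus the map

$$
g_{w,w'}(y)=r_wy+f_w(0)+f'_{w'}(0)
$$

satisfies $g_{w,w'}(x+x')=f_w(x)+f'_{w'}(x')$. In particular, it sends $[-2R,2R]$ into itself. By (2.1), $\eta$ is fixed by the operator

$$
T\zeta=\sum_{(w,w')\in\mathcal A}p_wp'_{w'}\,(g_{w,w'})_*\zeta .
$$

On probability measures on $[-2R,2R]$, this operator contracts the Wasserstein distance by the factor $\max_ir_i<1$. So $\eta$ is its only fixed probability measure.

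The operator $T$ preserves both singularity and absolute continuity. By uniqueness of the Lebesgue decomposition, it fixes the singular part and the absolutely continuous part of $\eta$. Each part is therefore a multiple of $\eta$, and one of them must vanish. ∎

## 4. Small families of heavy words

We now turn the hypothesis on $d_q$ into small sets of large mass. From here to the end of Section 5, we take $q=3/2$ in case (a) of Theorem B and $q=2$ in case (b). We put

$$
q^*=\frac q{q-1}\in\{3,2\},\qquad d=d_q(\Phi),\qquad d'=d_q(\Psi).
$$

For a set of words $W$, write $p(W)=\sum_{w\in W}p_w$.

**Lemma 4.1.** *For every $L\ge1$ there is a non-empty set $W$ of words, none of which is a prefix of another, such that:*

1. *every $w\in W$ has length at most $CL$ and satisfies $r_w\le e^{-L}$;*
2. *$\#W\le CL^2e^{dL}\,p(W)^{q^*}$.*

*Proof.* Let $\mathcal S$ be the set of words $w$ such that $r_w\le e^{-L}$, while every proper prefix of $w$ has ratio larger than $e^{-L}$. Every infinite sequence has exactly one prefix in $\mathcal S$. The words in $\mathcal S$ satisfy (1), as well as $r_w\ge ce^{-L}$.

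By (1.1), the numbers $p_i^qr_i^{-(q-1)d}$ form a probability vector. Therefore $\sum_{w\in\mathcal S}p_w^qr_w^{-(q-1)d}=1$, and so

$$
\sum_{w\in\mathcal S}p_w^{\,q}\ge c\,e^{-(q-1)dL}.
$$

Split $\mathcal S$ into the classes $\{w: e^{-j-1}<p_w\le e^{-j}\}$, for integers $j\ge0$. Since the words have length at most $CL$, at most $CL$ classes are non-empty. Hence one class $W$, with index $j$, satisfies

$$
\#W\,e^{-qj}\ge cL^{-1}e^{-(q-1)dL}.
$$

As $p(W)\ge\#W\,e^{-j-1}$, we obtain

$$
\frac{p(W)^q}{(\#W)^{q-1}}\ \ge\ e^{-q}\,\#W\,e^{-qj}\ \ge\ cL^{-1}e^{-(q-1)dL}.
$$

Raising this to the power $1/(q-1)\le2$ gives (2). ∎

Apply the lemma to both systems to obtain sets $W$ and $W'$. Let $\ell\le CL$ be the maximal length of their words, and define

$$
\rho=p(W)\,p'(W'),\qquad
J=\bigcup_{w\in W,\ w'\in W'}\big(f_w(I)+f'_{w'}(I)\big).
$$

The number $\rho$ is the probability that $\omega$ starts with a word of $W$ and $\omega'$ starts with a word of $W'$. Each interval in the union has length at most $4Re^{-L}$. Hence

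$$
|J|\le CL^4\,e^{-(1-d-d')L}\,\rho^{\,q^*}. \tag{4.1}
$$

## 5. Proof of Theorem B

By Proposition 3.6, it suffices to find sets $F_L$ with $|F_L|\to0$ and $\eta(F_L)$ bounded away from zero.

Fix $L\ge1$ and keep the notation of Section 4. With $c_0$ as in Proposition 3.5, let

$$
N=\left\lceil\Big(\frac{2\ell}{c_0\rho}\Big)^2\right\rceil\ \le\ C\Big(\frac L\rho\Big)^2. \tag{5.1}
$$

### 5.1. Successful meetings

A *success* is a regular meeting $(n,n')$ with $n\le N$ such that $\sigma^n\omega$ starts with a word of $W$ and $\sigma^{n'}\omega'$ starts with a word of $W'$. Let $M$ be the number of successes.

**Lemma 5.1.** $\mathbb P(M\ge1)\ge1/4$.

*Proof.* The event that $(n,n')$ is a regular meeting is independent of $(\sigma^n\omega,\sigma^{n'}\omega')$. By Proposition 3.5 and (5.1),

$$
\mathbb EM=\rho\,G_N(0)\ge2\ell . \tag{5.2}
$$

Let $M_{n,n'}$ be the number of successes $(\tilde n,\tilde n')$ with $\tilde n\ge n$ and $\tilde n'\ge n'$. Since meetings are totally ordered,

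$$
M^2\le2\sum_{n,n'}\mathbf 1_{\{(n,n')\text{ is a success}\}}\,M_{n,n'} . \tag{5.3}
$$

Fix $(n,n')$ and condition on the first $n+\ell$ letters of $\omega$ and the first $n'+\ell$ letters of $\omega'$. These letters determine whether $(n,n')$ is a success. They also determine $\delta=S'_{n'+\ell}-S_{n+\ell}$. We split the successes counted by $M_{n,n'}$ into two groups.

The first group consists of those with $\tilde n<n+\ell$ or $\tilde n'<n'+\ell$. By Remark 3.4, it has at most $2\ell$ elements.

For any other success, the pair $(\tilde n-n-\ell,\ \tilde n'-n'-\ell)$ is a $\delta$-meeting of $(\sigma^{n+\ell}\omega,\sigma^{n'+\ell}\omega')$. Its first coordinate is at most $N$, and it is regular by Lemma 3.2(2). It is also followed by words of $W$ and $W'$. The conditional expected size of this second group is therefore at most

$$
\rho\,G_N(\delta)\le\rho\,G_N(0)=\mathbb EM .
$$

Taking expectations in (5.3) and using (5.2), we get

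$$
\mathbb E(M^2)\le2\,\mathbb EM\,(2\ell+\mathbb EM)\le4\,(\mathbb EM)^2 .
$$

The Cauchy–Schwarz inequality now gives $\mathbb P(M\ge1)\ge(\mathbb EM)^2/\mathbb E(M^2)\ge1/4$. ∎

### 5.2. Location of the meetings

**Lemma 5.2.** *There is a deterministic set $\mathcal T\subset\{v\in\mathbb Z^2:\lambda(v)\le1\}$ with $\#\mathcal T\le CN^{q^*/2}$ and with the following property. With probability at least $7/8$, every meeting $(n,n')$ with $n\le N$ has $S_n\in\mathcal T$.*

*Proof.* In case (a), Kolmogorov's maximal inequality gives $K$ such that

$$
\mathbb P\Big(\max_{n\le N}\|S_n-nm\|>K\sqrt N\Big)\le\frac18 .
$$

Let $\mathcal T$ consist of the $v\in\mathbb Z^2$ with $\lambda(v)\le1$ that lie within distance $K\sqrt N$ of the segment from $0$ to $Nm$. It has at most $CN^{3/2}$ elements.

In case (b), all the steps of $S'$ are equal to $m'$. At a meeting with $n\le N$ we have $S_n=n'm'$ and $\|S_n\|\le CN$, so $n'\le CN$. We take $\mathcal T=\{n'm':0\le n'\le CN\}$. ∎

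### 5.3. End of the proof of Theorem B

Define

$$
F_L=[-2R,2R]\cap\bigcup_{v\in\mathcal T}\lambda(v)\,\big(Q^{-1}\mathbb Z+J\big).
$$

Suppose that $(n,n')$ is a success, and let $v=S_n=S'_{n'}$. By (2.1),

$$
Y=Z_n+Z'_{n'}+\lambda(v)\big(X(\sigma^n\omega)+X'(\sigma^{n'}\omega')\big).
$$

Lemma 3.2(3) gives $Z_n+Z'_{n'}\in\lambda(v)Q^{-1}\mathbb Z$. The sum in parentheses lies in $J$, by the definition of a success. Thus $Y\in F_L$ whenever $v\in\mathcal T$. Lemmas 5.1 and 5.2 yield

$$
\eta(F_L)\ge\frac14-\frac18=\frac18 . \tag{5.4}
$$

We now bound the Lebesgue measure of $F_L$. For $v\in\mathcal T$, the set $\lambda(v)(Q^{-1}\mathbb Z+J)$ has period $\lambda(v)/Q\le1$. It occupies a proportion at most $Q|J|$ of each period. Its intersection with $[-2R,2R]$ therefore has measure at most $(4R+1)Q|J|$.

By Lemma 5.2, (5.1) and (4.1),

$$
|F_L|\le CN^{q^*/2}|J|
\le C\Big(\frac L\rho\Big)^{q^*}L^4e^{-(1-d-d')L}\rho^{\,q^*}
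\le CL^7e^{-(1-d-d')L}.
$$

Since $d+d'<1$, the right-hand side tends to zero as $L\to\infty$. Together with (5.4), this shows that $\eta$ is not absolutely continuous. By Proposition 3.6, it is singular. ∎

## 6. Proof of Theorem A

We show that any system can be perturbed to an arithmetic one whose drift lies on the diagonal. We then apply Theorem B and a Baire argument.

### 6.1. Density of neutral systems

**Definition 6.1** (Neutral system)**.** An arithmetic system is *neutral* if the two entries of its drift are equal.

If the drift is $(a,a)$, then $a\log6=-\sum_ip_i\log r_i>0$. Hence any two neutral systems form an aligned pair. A system with rational translations and all ratios equal to $1/6$ is neutral.

**Proposition 6.2.** *Neutral systems with rational weights are dense in $\mathcal P_k$.*

*Proof.* It is enough to approximate a system $(r,t,p)$ in which $t$ and $p$ are rational. Fix $\varepsilon>0$ so small that $e^\varepsilon r_i<1$ for all $i$.

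Let $A_i$ be the set of integers $z$ for which there is $b\in\mathbb Z$ with

$$
|z\log2+b\log6+\log r_i|<\varepsilon . \tag{6.1}
$$

The rotation by $\log2$ on $\mathbb R/(\log6)\mathbb Z$ is minimal. So there is $K>0$ such that every real number lies within distance $K$ of each $A_i$.

The vector $u=(p_2,-p_1,0,\dots,0)$ satisfies $\sum_ip_iu_i=0$. For large $H$, choose $z_i\in A_i$ with $|z_i-Hu_i|\le K$, and choose $b_i$ as in (6.1). Put

$$
v_i=(b_i+z_i,\,b_i),\qquad \tilde r_i=\lambda(v_i)=6^{-b_i}2^{-z_i}.
$$

Then $|\log\tilde r_i-\log r_i|<\varepsilon$.

The integer $z_1-z_2$ tends to infinity with $H$, whereas $\Delta=\sum_ip_iz_i$ satisfies $|\Delta|\le K$. Therefore

$$
\tilde p=p+\frac{\Delta}{z_1-z_2}\,(-1,1,0,\dots,0)
$$

tends to $p$ as $H\to\infty$. For large $H$, it is a rational probability vector with positive entries.

Finally, $\sum_i\tilde p_iz_i=0$. This sum is the difference of the two entries of $\sum_i\tilde p_iv_i$. So $(\tilde r,t,\tilde p)$ is neutral. ∎

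### 6.2. End of the proof of Theorem A

The next lemma is standard, compare [SV].

**Lemma 6.3.** *The set of pairs $(\Phi,\Psi)$ for which $\mu_\Phi*\mu_\Psi$ is singular is a $G_\delta$ subset of $\mathcal P_k\times\mathcal P_{k'}$.*

*Proof.* A probability measure $\eta$ on $\mathbb R$ is singular if and only if, for every $j\ge1$, there is an open set $O$ with

$$
|O|<2^{-j}\qquad\text{and}\qquad\eta(O)>1-2^{-j}.
$$

One implication follows from outer regularity, and the other from the Borel–Cantelli lemma. For each $j$, this condition on $\eta$ is open in the weak topology.

The law of $Z_n$ depends continuously on the system, and $Z_n$ converges to $X$ locally uniformly in the parameters. Here, for a general system, $Z_n$ denotes $f_{\omega_1\dots\omega_n}(0)$. Hence $(\Phi,\Psi)\mapsto\mu_\Phi*\mu_\Psi$ is weakly continuous, and the lemma follows. ∎

By Lemma 6.3, the singular parameters form a $G_\delta$ subset of each of the three open sets in Theorem A. By Proposition 6.2, the parameters at which all the systems involved are neutral are dense in each of these sets.

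At such parameters the relevant pair is aligned. The convolution is then singular, by Theorem B(a) for the sets (1) and (2), and by Theorem B(b) for the set (3). This proves the three residual statements.

The last assertion of Theorem A is Proposition 7.2 below. ∎

## 7. Examples of singular supercritical pairs

### 7.1. Two maps

Let $\Phi_0$ be the system

$$
f_1(x)=\frac x2,\qquad f_2(x)=\frac{x+2}3,\qquad p=\Big(\frac14,\frac34\Big).
$$

**Proposition 7.1.** *The pair $(\Phi_0,\Phi_0)$ is supercritical, and $d_{3/2}(\Phi_0)<1/2$. If $X$ and $X'$ are independent with law $\mu_{\Phi_0}$, then $X+uX'$ has a singular law for every rational $u\ne0$.*

*Proof.* The convex hull of the support is $[0,1]$. Its images are $[0,1/2]$ and $[2/3,1]$, so $\Phi_0$ is separated. Since $(256/27)^2>81>54$,

$$
s(\Phi_0)=\frac{\log(256/27)}{\log54}>\frac12 .
$$

Next, $1.18^4<2$ and $6.83^4<3^7$. Therefore

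$$
\sum_ip_i^{3/2}r_i^{-1/4}=\frac{2^{1/4}+3^{7/4}}8>\frac{1.18+6.83}8>1 .
$$

The sum in (1.1) increases with $d_q$, so $d_{3/2}(\Phi_0)<1/2$.

The system $\Phi_0$ is arithmetic, with drift $(1/4,3/4)$. The law of $uX'$ is obtained by multiplying the translations by $u$. For rational $u$, this gives an arithmetic system with the same drift and the same $d_{3/2}$. Theorem B(a) applies. ∎

Since $\log2/\log3$ is irrational, these singular measures have dimension one by [HS]. Their Fourier transforms tend to zero by [LS].

**Proposition 7.2.** *For all $k,k'\ge2$, the supercritical pairs with $d_{3/2}(\Phi)+d_{3/2}(\Psi)<1$ form a non-empty open subset of $\mathcal P_k\times\mathcal P_{k'}$.*

*Proof.* All the conditions are open. Add to $\Phi_0$ a further $k-2$ maps that send $[0,1]$ onto pairwise disjoint subintervals of $(1/2,2/3)$. Give each of them weight $\varepsilon$, and multiply the two original weights by $1-(k-2)\varepsilon$.

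The resulting system is separated. For small $\varepsilon$, the strict inequalities $s>1/2$ and $\sum_ip_i^{3/2}r_i^{-1/4}>1$ persist. The same construction with $k'$ maps gives the second system. ∎

### 7.2. Dimensions close to one

Fix $a\in(0,1/2)$. For small $\varepsilon>0$, take a separated system $\Phi_\varepsilon$ with

$$
r=(a,\,a,\,\varepsilon^7),\qquad
p=\Big(\frac{1-\varepsilon}2,\,\frac{1-\varepsilon}2,\,\varepsilon\Big).
$$

As $\varepsilon\to0$, the dimension $s(\Phi_\varepsilon)$ tends to $\log2/\log(1/a)$. This limit is close to one when $a$ is close to $1/2$.

The third term of the sum in (1.1) is less than one. This gives

$$
d_{3/2}(\Phi_\varepsilon)<\frac37,\qquad d_2(\Phi_\varepsilon)<\frac27 .
$$

Thus Theorem A(1) applies near $(\Phi_\varepsilon,\Phi_\varepsilon)$, where the sum of the dimensions can be as close to two as desired.

Finally, let $\Psi$ consist of $x/6$ and $(x+5)/6$ with equal weights. Then $s(\Psi)=d_2(\Psi)=\log2/\log6<1/2$. Theorem A(3) applies near $\Phi_\varepsilon$. So there is an open set of Cantor measures of dimension close to one in which the generic member has a singular convolution with this fixed central Cantor measure.
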